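\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}\newcommand{\bP}{\mathbb P}
\newcommand{\bx}{\mathbf x}\newcommand{\by}{\mathbf y}\newcommand{\bz}{\mathbf z}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}\newcommand{\fe}{\mathfrak e}\newcommand{\fp}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}\newcommand{\fm}{\mathfrak m}
\newcommand{\cL}{\mathcal L}\newcommand{\cX}{\mathcal X}\newcommand{\cV}{\mathcal V}
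\newcommand{\cH}{\mathcal H}\newcommand{\cW}{\mathcal W}\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}

\title{On Khintchine's theorem for quartic del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the Khintchine--Jarn\'ik theorem for intrinsic approximation on every smooth quartic del Pezzo surface over $\Q$ with a rational point and a conic, and its divergence half on a class of smooth cubic surfaces.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $V$ be a smooth del Pezzo surface over $\Q$ of degree $3$ or $4$, embedded anticanonically, with $V(\Q)\ne\emptyset$. Let $U$ be the complement of its lines, $H$ the usual height, $\rho$ the rank of $\operatorname{Pic}V$, and $\cV$ the closure of $V(\Q)$ in $V(\R)$. Fix a Riemannian distance on the ambient real projective space. For a non-increasing function $\psi:[1,\infty)\to(0,\infty)$, put
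\[
\cW(\psi)=\{z\in\cV:\ \dist(z,P)<\psi(H(P))\text{ for infinitely many }P\in U(\Q)\}.
\]
Our aim is to determine the size of $\cW(\psi)$, in particular for surfaces that have no birational parametrization over $\Q$.

The problem of approximating real points of a variety by its own rational points goes back at least to Lang \cite{Lang}. On projective space the metric theory consists of the theorems of Khintchine and Jarn\'ik. On $V$, Manin's conjecture \cite{FMT} predicts about $B(\log B)^{\rho-1}$ points of $U(\Q)$ of height at most $B$. The Borel--Cantelli lemma then suggests the following law, where $\cH^\sigma$ is Hausdorff measure.

\begin{problem}[Khintchine--Jarn\'ik law]\label{prob}
For $0<\sigma\le2$, let
\[
\Sigma_\sigma(\psi)=\sum_{n\ge2}\psi(n)^\sigma(\log n)^{\rho-1}.
\]
Is $\cH^\sigma(\cW(\psi))$ equal to $0$ when $\Sigma_\sigma(\psi)$ converges, and to $\cH^\sigma(\cV)$ when it diverges?
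\end{problem}

The convergence half only needs an upper bound for the number of points. The divergence half asks that the points of height at most $B$ be spread out at the scale where a disc contains one of them on average. Counting alone does not give this. Indeed, the law takes a different form on the split quadric surface \cite{FKMS}.

Theorems of this type are known for spheres and quadrics, by work of Dru\c tu \cite{Drutu}, Kleinbock and Merrill \cite{KM}, and Fishman, Kleinbock, Merrill and Simmons \cite{FKMS}. Ghosh, Gorodnik and Nevo \cite{GGN} treat homogeneous varieties of semisimple groups, and de Saxc\'e \cite{dS} treats flag varieties. All of this work rests on a transitive group action, whereas our surfaces have finite automorphism groups. On the counting side, Frei, Loughran and Sofos \cite{FLS} proved the lower bound in Manin's conjecture for many conic bundle surfaces. For a smooth quartic del Pezzo surface with a rational point and a nonsingular conic over $\Q$, Browning and Sofos \cite{BS} proved that
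\begin{equation}\label{eq:BS}
\#\{P\in U(\Q):H(P)\le B\}\asymp B(\log B)^{\rho-1}.
\end{equation}
We solve Problem \ref{prob} for this whole class.

\begin{thm}\label{thm:quartic}
Let $V\subset\bP^4$ be a smooth quartic del Pezzo surface over $\Q$ that has a rational point and contains a nonsingular conic defined over $\Q$. Then for $0<\sigma\le2$,
\[
\cH^\sigma(\cW(\psi))=\begin{cases}0,&\Sigma_\sigma(\psi)<\infty,\\ \cH^\sigma(\cV),&\Sigma_\sigma(\psi)=\infty.\end{cases}
\]
\end{thm}

\begin{corollary}\label{cor}
For such a surface and almost every $z\in\cV$, the inequality
\[
\dist(z,P)<H(P)^{-1/2}(\log H(P))^{-a}
\]
has infinitely many solutions $P\in V(\Q)$ if and only if $a\le\rho/2$. For $a\ge1/2$, the set $\cW(n\mapsto n^{-a})$ has Hausdorff dimension $1/a$.
\end{corollary}

\begin{remark}
By Salberger and Skorobogatov \cite{SS}, the set $\cV$ is a union of connected components of $V(\R)$. A general surface in Theorem \ref{thm:quartic} has $\rho=2$, and it is then not rational over $\Q$ \cite{Isk}. An example is
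\[
x_0x_1=x_2x_3,\qquad x_4^2=x_0^2-2x_1^2+x_2^2+x_3^2.
\]
We know of no earlier Khintchine theorem for a del Pezzo surface that is not rational over $\Q$.
\end{remark}

The method also reaches cubic surfaces, including the Fermat cubic.

\begin{thm}\label{thm:cubic}
Let $V\subset\bP^3$ be a smooth cubic surface over $\Q$ with $\rho\ge4$ that contains two intersecting lines defined over $\Q$. If $0<\sigma\le 2$ and $\Sigma_\sigma(\psi)=\infty$, then $\cH^\sigma(\cW(\psi))=\cH^\sigma(\cV)$.
\end{thm}

We do not prove the convergence half for cubic surfaces. It would follow from the upper bound in Manin's conjecture.

The proof has three ingredients. First, the rational points on a conic of the fibration come from finitely many plane lattices, whose number is a sum of genus characters. We average this sum by the method of Daniel \cite{Daniel}, de la Bret\`eche and Tenenbaum \cite{BT13}, and Browning and Sofos \cite{BS}, which uses Hooley's $\Delta$-function.

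Second, the directions of vectors in incommensurable lattices behave independently. Marklof and Str\"ombergsson \cite{MS} deduced this from Ratner's theorem. We need a polynomial rate, which we take from Lindenstrauss, Mohammadi and Wang \cite{LMW}.

Third, we show that lattices attached to neighbouring fibres are never close to being commensurable with small index. This rigidity is the main new point. It comes from Liouville's inequality, applied to the points where the conics meet the lines of the surface.

\section{Outline}

This section is informal, and nothing later depends on it. A quartic surface with a conic has an equation
\[
w^2=q(s,t;u,v),
\]
where $q$ has bidegree $(2,2)$. Fix a primitive vector $\bx=(s,t)$ of size $G$. In \S\ref{sec:red} we attach to the conic over $\bx$ some unimodular lattices $\Lambda\subset\R^2$. Each $\bz\in\Lambda$ gives a rational point of height $O(G^2|\bz|^2)$, whose position on the real conic is the slope of $\bz$. In \S\ref{sec:count} we show that there are about $G^2(\log G)^{\rho-2}$ such lattices in all.

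Let $\beta=(B(\log B)^{\rho-1})^{-1/2}$. We want the discs of radius $\beta$ around the points of height $O(B)$ to cover a positive proportion of the surface. We take $G$ between $B^{1/4+\eta}$ and $B^{1/4+2\eta}$, with $\eta$ small. A strip of width $\beta$ around a real fibre then contains $B^{O(\eta)}$ of our conics, and each of them covers a proportion $B^{-O(\eta)}$ of the strip. We must show that these thin sets are pairwise independent.

By \cite{LMW} this holds unless two lattices are commensurable, with index $B^{O(\eta)}$, up to an error $B^{-1/2+O(\eta)}$. Now eight of the lines of the surface are sections of the fibration. In a basis of $\Lambda$ they meet the conic in algebraic points of height at most about $G^{5/6}\approx B^{5/24}$. Two such points that agree to within $B^{-1/2+O(\eta)}$ at every infinite place are equal. So the two conics carry the same configuration of eight points, which forces them to coincide. This is proved in \S\ref{sec:rigid}. The second moment is computed in \S\ref{sec:moment}, and the theorems are deduced in \S\ref{sec:proof}.

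\section{Background and notation}

\subsection{Notation}
We write $\tau$ for the divisor function and $\omega$ for the number of distinct prime factors. The letter $\epsilon$ denotes an arbitrarily small positive number, and $C$ a constant that may change from line to line. For $\by=(y_1,y_2)$ we put $\by^2=(y_1^2,y_1y_2,y_2^2)$. This is a zero of the form $\Phi_0=Y_2^2-Y_1Y_3$.

Let $\lambda(\Lambda)$ be the length of a shortest nonzero vector of a lattice $\Lambda\subset\R^2$. A symmetric convex set of area $A$ contains $O(1+A/\det\Lambda)$ primitive vectors of $\Lambda$. If $\Omega\subset[-Z,Z]^2\setminus\{0\}$ is semialgebraic of bounded complexity, then
\begin{equation}\label{eq:dav}
\#(\Omega\cap\Lambda)=\frac{\vol\Omega}{\det\Lambda}+O\Big(\frac Z{\lambda(\Lambda)}\Big).
\end{equation}
This is Davenport's lemma if $\lambda(\Lambda)\le2Z$, and is trivial otherwise. For fixed $W$ it also holds for a coset of $W\Lambda$ in $\Lambda$, with the main term divided by $W^2$.

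For unimodular lattices $\Lambda,\Lambda'$, let $n(\Lambda,\Lambda')$ be the least positive integer $n$ with $\sqrt n\,\Lambda'\subset\Lambda$, or $\infty$ if there is none. If it is finite, then $\Lambda/\sqrt n\,\Lambda'$ is cyclic of order $n$. The function $n(\cdot,\cdot)$ is symmetric and submultiplicative.

\subsection{The conic bundle}\label{sec:bundle}
We treat both theorems together. In the \emph{quartic case} put $X=V$. In the \emph{cubic case}, contract one of the two lines. This gives a smooth quartic del Pezzo surface $X$ and a point $P_1\in X(\Q)$ off its lines, and $V$ is the projection of $X$ from $P_1$. The other line becomes a nonsingular conic on $X$.

The plane of the conic lies in one quadric of the pencil defining $X$. That quadric has rank four and contains a rational plane, so we may write it as $x_0x_1=x_2x_3$. Its vertex is not on $X$, so we can complete the square in $x_4$ in a second equation. Putting $(x_0,\dots,x_4)=(su,tv,tu,sv,w)$, we may assume that $X$ is given by
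\[
\Phi_\bx(u,v,w):=w^2-q_\bx(u,v)=0,\qquad q_\bx=a(\bx)u^2+2b(\bx)uv+c(\bx)v^2,
\]
where $\bx=(s,t)$ and $a,b,c$ are integral quadratic forms. These changes alter heights and distances by bounded factors, which does not affect the theorems.

Let $\pi:X\to\bP^1$ be the map $(s:t)$. Since $X$ is smooth, the quartic $F=b^2-ac$ is separable. Let $F_1,\dots,F_r$ be its irreducible factors, of degrees $n_i$. Put $F^*=F$ in the quartic case. In the cubic case put $F^*=F_0F$, where $F_0$ is a primitive linear form vanishing at $\pi(P_1)$. Then $F^*$ is separable, and we let $r^*$ be its number of irreducible factors. We may assume that $F^*(1,0)\neq0$.

Let $k_i=\Q(\theta_i)$, where $F_i(\theta_i,1)=0$. For $i\ge1$, the form $q_{(\theta_i,1)}$ is $\varepsilon_i$ times the square of a nonzero linear form over $k_i$, with $\varepsilon_i\in k_i^\times$. Let $\chi_i$ be the character of $k_i(\sqrt{\varepsilon_i})/k_i$, and let $\chi_0$ be trivial. Call $i$ \emph{split} if $\chi_i$ is trivial. The Picard rank of a conic bundle is two plus the number of split singular fibres (see \cite{FLS}). So there are $\rho-2$ split indices in both cases. In the cubic case, some $i\ge1$ is split.

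The sixteen lines of $X$ are the eight components of singular fibres of $\pi$, and the eight \emph{horizontal lines}
\[
(u,v,w)=(u_j,v_j,\pm\ell_j(\bx)),\qquad 1\le j\le4.
\]
Here the points $(u_j:v_j)$ are distinct and the $\ell_j$ are linear forms. Fix a Galois number field $k\subset\C$ over which all the lines are defined, and scale these data to be integral. A section meets a singular fibre at a smooth point, so $\ell_j$ does not vanish at any root of $F$.

Let $W$ be divisible by all primes $p\le11$, by all primes ramified in $k$, and by the finitely many primes at which one of the above facts fails after reduction.

\subsection{Divisors and Hooley's $\Delta$-function}
A root of $F_i$ modulo a prime $p\nmid W$ is the same as a prime $\fp$ of $k_i$ of norm $p$. By a \emph{divisor} we mean a formal product $\fd=\prod\fp^e$ of such primes, for all $i$, in which distinct primes have distinct norms. We write $\fd=(\fd_i)$, $d_i=N\fd_i$, $d=N\fd=\prod d_i$ and $\chi(\fd)=\prod\chi_i(\fd_i)$. By Hensel's lemma, $\fd$ determines a root $\theta$ of $F^*(\cdot,1)$ modulo $d$, and hence a lattice
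\[
M_\fd=\{(s,t)\in\Z^2:s\equiv\theta t\bmod d\}
\]
of index $d$. For primitive $\bx$ with $F^*(\bx)\ne0$, let $\fa_i(\bx)$ be the part of the ideal $(s-\theta_it)$ prime to $W$. Then $\fa(\bx)=(\fa_i(\bx))$ is a divisor, and $\fd\mid\fa(\bx)$ if and only if $\bx\in M_\fd$.

For an ideal $\fa$ of $k_i$ and a character $\chi$, put
\[
\Delta(\fa;\chi)=\sup_{y>0,\ 0\le h\le1}\Big|\sum_{\fd\mid\fa,\ y<N\fd\le e^hy}\chi(\fd)\Big|,\qquad\Delta(\fa)=\Delta(\fa;1).
\]
For coprime $\fa,\fb$ we have $\Delta(\fa\fb;\chi)\le\tau(\fb)\Delta(\fa;\chi)$. The next result extends work of Tenenbaum and of de la Bret\`eche and Tenenbaum \cite{BT12} to number fields. It is also the input used in \cite{BS}.

\begin{thm}[Sofos \cite{Sofos}]\label{thm:hooley}
As $\fa$ runs over the ideals of $k_i$ that are divisors in the above sense,
\[
\sum_{N\fa\le G}\frac{\Delta(\fa)}{N\fa}\ll_\epsilon(\log G)^{1+\epsilon},\qquad
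\sum_{N\fa\le G}\frac{\Delta(\fa;\chi_i)^2}{N\fa}\ll_\epsilon(\log G)^{1+\epsilon}\quad\text{if }\chi_i\ne1.
\]
\end{thm}

\subsection{A sieve in thin regions}
We need the bound of Shiu \cite{Shiu} and of Nair and Tenenbaum \cite{NT} in regions that may be very narrow. The proof is theirs, and we include it for completeness.

\begin{lemma}\label{lem:sieve}
Fix $A,c>0$. Let $f\ge0$ be a function on divisors with $f(\fa\fb)\le\tau(\fb)^Af(\fa)$ whenever $N\fa$ and $N\fb$ are coprime. Let $G\geq 2$, and let $\Omega\subset[-G,G]^2$ be convex. Suppose that $\gamma\Omega$ contains a disc of radius $G^c$ for some $\gamma\in\GL_2(\Z)$. Then
\[
\sum_{\substack{\bx\in\Omega\ \mathrm{primitive}\\F^*(\bx)\ne0}}f(\fa(\bx))\ll_{A,c}\frac{\vol\Omega}{(\log G)^{r^*}}\,\mathcal E,
\qquad \mathcal E=\sum_{N\fd\le G}\frac{f(\fd)}{N\fd}.
\]
\end{lemma}

\begin{proof}
We may take $G$ large. Put $z=G^{c/20}$ and $h(b)=\prod_{p\mid b}(1+10/p)$. The perimeter of $\gamma\Omega$ is $O(G^{-c}\vol\Omega)$. So the integer points of $\Omega$ are equidistributed to every modulus up to $z^{10}$, with relative error $O(G^{-c/2})$. Let $b=N\fb\le z$ and $2\le y\le z$. By Selberg's sieve, the number of $\bx\in\Omega\cap M_\fb$ for which $F^*(\bx)$ has no prime factor $p<y$ with $p\nmid bW$ is
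\begin{equation}\label{eq:selberg}
\ll\vol\Omega\cdot h(b)b^{-1}(\log y)^{-r^*}.
\end{equation}

Next fix $K\ge0$, let $j\ge1$, and suppose that $\nu=Kj/\log z\le1/10$. Write $h(b)b^\nu=\sum_{\fe\|\fb}g(\fe)$, where $g$ is multiplicative and $g(\fp^e)=h(p)p^{e\nu}-1$. The sum of $\tau(\fe)^Ag(\fe)/N\fe$ over $z^{1/j}$-smooth $\fe$ is $O_K(1)$. Hence
\begin{equation}\label{eq:rankin}
\sum_{b\le z,\ \fb\ z^{1/j}\text{-smooth}}f(\fb)h(b)b^{\nu-1}\ll_K\mathcal E.
\end{equation}

Order the prime powers in $\fa(\bx)$ by increasing $p$. Write $\fa(\bx)=\fb\fc$, where $\fb$ is the longest initial product of norm at most $z$. Let $p$ be the least prime dividing $N\fc$, with $p=\infty$ if $\fc=1$.

If $p>z^{1/2}$, then $\tau(\fc)\ll1$. Now \eqref{eq:selberg}, and \eqref{eq:rankin} with $K=0$ and $j=1$, give the required bound.

If $p\le z^{1/2}$ and $b\le z^{1/2}$, then $\fa(\bx)$ is divisible by some $\fp^e$ with $e\ge2$ and $z^{1/2}<p^e\le z$. There are $O(z^{-1/4}\vol\Omega)$ such $\bx$. If $b>z^{1/2}$ and $p\le(\log G)^2$, Rankin's trick with exponent $2/5$ shows that there are $O(z^{-1/6}\vol\Omega)$ such $\bx$. Both cases are acceptable, as $f(\fa(\bx))\ll G^\epsilon f(1)$.

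Otherwise $b>z^{1/2}$ and $z^{1/(j+1)}<p\le z^{1/j}$, with $2\le j\le\log z/\log\log G$. Then $\tau(\fc)^A\le C^j$ and $1\le e^{-Kj/2}b^\nu$. By \eqref{eq:selberg} and \eqref{eq:rankin}, these terms contribute $O_K(C^jj^{r^*}e^{-Kj/2})$ times the required bound. We choose $K$ large and sum over $j$.
\end{proof}

\subsection{Pairs of lattices}
Put
\[
a_T=\begin{pmatrix}T^{1/2}&0\\0&T^{-1/2}\end{pmatrix},\qquad u_\zeta=\begin{pmatrix}1&\zeta\\0&1\end{pmatrix}.
\]
Let $\SL_2(\R)$ act diagonally on the space $\mathcal Y=(\SL_2(\R)/\SL_2(\Z))^2$ of pairs of unimodular lattices. Give $\mathcal Y$ its invariant probability measure, and the distance coming from a right-invariant Riemannian metric.

\begin{thm}[Lindenstrauss, Mohammadi and Wang {\cite[Theorem 1.1]{LMW}}]\label{thm:LMW}
There are $A,\kappa>0$ and a Sobolev norm $\mathcal S$ with the following property. Let $y_0$ lie in a fixed compact subset of $\mathcal Y$, let $R$ be large in terms of that subset, and let $T\ge R^A$. Then at least one of the following holds.
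\begin{enumerate}
\item For all $\varphi\in C_c^\infty(\mathcal Y)$ we have $\big|\int_0^1\varphi(a_Tu_\zeta y_0)\,d\zeta-\int_{\mathcal Y}\varphi\big|\le\mathcal S(\varphi)R^{-\kappa}$.
\item The point $y_0$ is within $R^A(\log T)^AT^{-1}$ of a periodic $\SL_2(\R)$-orbit of volume at most $R$.
\end{enumerate}
\end{thm}

The orbit of $(\Lambda_1,\Lambda_2)$ is periodic exactly when $n=n(\Lambda_1,\Lambda_2)$ is finite. The stabilizer is then conjugate to $\Gamma_0(n)$, so the volume is $\gg n$.

We also use a standard consequence of Selberg's eigenvalue bound \cite[Theorem 3.2]{NS}. There is a $c_0>0$ such that, for $n\le Z^{c_0}$ and any $\gamma_0\in\SL_2(\Z/n\Z)$,
\begin{equation}\label{eq:NS}
\#\{\gamma\in\SL_2(\Z):\|\gamma\|\le Z,\ \gamma\equiv\gamma_0\bmod n\}\ll\frac{Z^2}{\#\SL_2(\Z/n\Z)}.
\end{equation}

\section{Initial reductions}\label{sec:red}

\subsection{Local coordinates}
For $\alpha\in\R$ write $q_\alpha=q_{(\alpha,1)}$ and $\Phi_\alpha=\Phi_{(\alpha,1)}$. The map $\alpha\mapsto[q_\alpha]\in\bP^2$ is nonconstant, because $F$ is separable. Let $\mathcal Z\subset\R$ be the finite set where this map is not an immersion, or where $F^*(\alpha,1)\prod_j\ell_j(\alpha,1)=0$.

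Fix a compact interval $I_0\subset\R\setminus\mathcal Z$ containing a rational number $s_0/t_0$ whose fibre has a rational point. Take $\bx_0=(s_0,t_0)$ primitive with $t_0>0$. Choose a smooth family of matrices $\jmath_\alpha\in\GL_3(\R)$, for $\alpha\in I_0$, with $\Phi_\alpha\circ\jmath_\alpha=\pm\Phi_0$. The formulae
\[
(s,t)=(\alpha,1),\qquad(u,v,w)=\jmath_\alpha(\zeta^2,\zeta,1)
\]
define a smooth chart $(\alpha,\zeta)\in I_0\times\R$ on $V(\R)$. Fix also a compact interval $J_0\subset\R$ and a sufficiently small $\eta>0$. Implied constants may depend on all these data, except that those in exponents $O(\eta)$ are absolute.

For a large power of two $G$ and an interval $I\subset I_0$, put
\[
\cX(G,I)=\{\bx\in\Z^2\text{ primitive}:\ \bx\equiv\bx_0\bmod W,\ G<t\le2G,\ s/t\in I\}.
\]
Write $m_i=N\fa_i(\bx)$ and $m=m_1\cdots m_r$. After replacing $W$ by a power of itself, the following hold on $\cX(G,I_0)$.
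\begin{itemize}
\item The ratios $F_i(\bx)/m_i$ are constant. So $m_i\asymp G^{n_i}$ and $m\asymp G^4$.
\item The form $\Phi_\bx$ is isotropic over $\R$, and over $\Q_p$ for every $p\mid W$.
\item We have $\chi_i(\fa_i(\bx))=\chi_i(\fa_i(\bx_0))$. Indeed, $(s-\theta_it)/(s_0-\theta_it_0)$ is positive at the real places and is close to $1$ at the places dividing $W$.
\end{itemize}

\subsection{Models of a fibre}
Let $\fp^e\|\fa_i(\bx)$, with $i\ge1$ and $e\geq1$. Since $q_\bx$ has rank one modulo $p$, there are coordinates over $\Z_p$ in which
\[
\Phi_\bx=w^2-\varepsilon u'^2-p^e\varepsilon'v'^2 .
\]
Here $\varepsilon,\varepsilon'$ are units, and $\varepsilon$ is a square if and only if $\chi(\fp)=1$. If $\chi(\fp)=-1$, the form is isotropic only for even $e$. Applying this to $\bx_0$, we find that
\begin{equation}\label{eq:recip}
\chi_i(\fa_i(\bx))=1\qquad(\bx\in\cX(G,I_0)).
\end{equation}

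We now list some sublattices $L_p\subset\Z_p^3$. If $\chi(\fp)=-1$, we allow only
\[
L_p=\{p^{e/2}\mid w,\ p^{e/2}\mid u'\},
\]
and only when $e$ is even. If $\chi(\fp)=1$, we factor $w^2-\varepsilon u'^2=Y_+Y_-$ and allow
\[
L_p=\{p^{a_p}\mid Y_+,\ p^{e-a_p}\mid Y_-\},\qquad0\le a_p\le e.
\]
In each case $L_p$ has index $p^e$, and $p^{-e}\Phi_\bx$ is unimodular on $L_p$. A \emph{model} of $\bx$ is a sublattice $L\subset\Z^3$ of index $m$ whose completions at all $p\mid m$ are on this list. The number of choices at the primes dividing $m_i$ is $\sum_{\fd\mid\fa_i(\bx)}\chi_i(\fd)$.

If $i\ge1$ is split, the components of the fibres over the roots of $F_i$ form two Galois orbits. Fix one of them. For every $p\mid m_i$, label $Y_\pm$ so that $Y_-=0$ is the reduction of a component in that orbit. We call $L$ \emph{admissible} if
\[
G^{n_i/3}\le\prod_{p\mid m_i}p^{a_p}\le G^{2n_i/5}\qquad\text{for every split }i\ge1.
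\]
When $\rho=2$, every model is admissible.

\subsection{From models to plane lattices}
The form $\Phi_\bx/m$ is integral on a model $L$, and has the fixed determinant $-F(\bx)/m$. It therefore lies in one of finitely many classes. It is unimodular over $\Z[1/W]$, and it is isotropic by the Hasse--Minkowski theorem. So over $\Z[1/W]$ it splits off a hyperbolic plane, and is equivalent to a unit multiple of $\Phi_0$. We choose one such equivalence for each class and clear denominators. This gives a linear map
\[
\iota:\Z^3\to L,\qquad\Phi_\bx\circ\iota=c_1m\Phi_0,
\]
which is an isomorphism over $\Z[1/W]$. Both $c_1$ and the index of the image take finitely many values.

Put $\alpha=s/t$, so that $\Phi_\bx(u,v,w)=t^2\Phi_\alpha(u,v,w/t)$. Every similitude of $\Phi_0$ is a scalar times the symmetric square of a $2\times2$ matrix. Hence there are $c_2\in\R$ with $|c_2|\asymp\sqrt m/t\asymp G$, and $g\in\GL_2(\R)$ with $\det g=\pm1$, such that
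\begin{equation}\label{eq:param}
\iota(\by^2)=(u,v,w)\quad\Longrightarrow\quad(u,v,w/t)=c_2\,\jmath_\alpha\big((g\by)^2\big).
\end{equation}
Put $\Lambda_L=g\Z^2$. Each nonzero $\bz=g\by\in\Lambda_L$ gives a point of $X(\Q)$ with coordinates $(\alpha,z_1/z_2)$. It is represented by the integer vector $(su,tv,tu,sv,w)$, which has size $O(G^2|\bz|^2)$. By changing the variable $\by$, we may take $g$ to be any basis matrix of $\Lambda_L$.

In the cubic case, let $d\mid m_0$. Then $d$ is prime to $mW$, and $P_1$ reduces modulo $d$ to a point of the smooth conic over $\bx$. This point corresponds under $\iota$ to some $\by_0\in\bP^1(\Z/d\Z)$. Let $\Lambda_{L,d}\subset\Lambda_L$ be the sublattice of index $d$ on which $\by$ is a multiple of $\by_0$ modulo $d$. For $\bz\in\Lambda_{L,d}$, the four linear forms that define the projection from $P_1$ are divisible by $d$. So the corresponding point of $V$ has height $O(G^2|\bz|^2/d)$. In the quartic case we allow only $d=1$, and put $\Lambda_{L,1}=\Lambda_L$.

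Call $(\bx,L,d)$ an \emph{admissible triple} if $L$ is admissible and $d\le G^\eta$. Let $\cL(\bx)$ be the family of unimodular lattices $d^{-1/2}\Lambda_{L,d}$, indexed by the admissible triples with $\lambda(\Lambda_L)\ge G^{-\eta/2}$.

\begin{prop}\label{prop:key}
These families have the following properties.
\begin{enumerate}
\item Let $\bx\in\cX(G,I_0)$ and $\Lambda\in\cL(\bx)$. Then $\lambda(\Lambda)\ge G^{-\eta}$. If $\bz\in\Lambda$ and $z_2\ne0$, then $(s/t,z_1/z_2)$ is a point of $V(\Q)$ of height $O(G^2|\bz|^2)$.
\item There is a function $f_0\le\tau^2$ with $\sum_{\Lambda,\Lambda'\in\cL(\bx)}n(\Lambda,\Lambda')^{-1/3}\le f_0(\fa(\bx))$, for which the bound in Lemma \ref{lem:sieve} is $O(\vol\Omega\,(\log G)^{\rho-2})$.
\item For every interval $I\subset I_0$ and all $G\ge G_0(I)$, we have
\[
\sum_{\bx\in\cX(G,I)}\#\cL(\bx)\gg|I|G^2(\log G)^{\rho-2},
\]
with a constant independent of $I$.
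\item Let $B$ be large and $B^{1/4}\le G,G'\le B^{1/4+2\eta}$. Let $\bx\in\cX(G,I_0)$, $\bx'\in\cX(G',I_0)$, $\Lambda\in\cL(\bx)$, $\Lambda'\in\cL(\bx')$ and $h\in\SL_2(\R)$. If
\[
|s/t-s'/t'|\le B^{-9/20},\qquad\|h-1\|\le B^{-9/20},\qquad n(\Lambda,h^{-1}\Lambda')\le B^{1/200},
\]
then $\bx=\bx'$ and $h=1$.
\end{enumerate}
\end{prop}

We have already proved (1). We prove (2) now, and (3) and (4) in the next two sections.

\begin{proof}[Proof of Proposition \ref{prop:key}(2)]
To $(\bx,L,d)$ and a prime $p\nmid W$, attach the $\Z_p$-span of the vectors $\iota(\by^2)$ with $g\by\in\Lambda_{L,d}$. For $p\mid m$ this is $L_p$. For $p\mid m_0$ it has elementary divisors $1,d,d^2$ in $\Z_p^3$. So its homothety class determines $L_p$ and $v_p(d)$.

If $n=n(\Lambda,\Lambda')$ is finite and prime to $p$, then \eqref{eq:param} shows that the spans attached to $\Lambda$ and $\Lambda'$ are homothetic. Thus $n$ is divisible by every prime at which the two triples differ. We may therefore take $f_0$ to be multiplicative, with
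\[
f_0(\fp^e)=\big(1+\chi(\fp)+\dots+\chi(\fp)^e\big)\big(1+ep^{-1/3}\big).
\]
There are $\rho-2$ split indices, so the prime ideal theorem gives $\mathcal E\ll(\log G)^{r^*+\rho-2}$.
\end{proof}

\section{Counting the lattices}\label{sec:count}

The following is a localized form of the divisor sums treated in \cite{FLS,BS}.

\begin{prop}\label{prop:count}
Fix an interval $I\subset I_0$. The number of admissible triples with $\bx\in\cX(G,I)$ is
\[
(c_3+o(1))|I|G^2(\log G)^{\rho-2},
\]
where $c_3>0$ does not depend on $I$.
\end{prop}

Put $D_i=G^{n_i/2}$. For non-split $i$, \eqref{eq:recip} lets us replace a divisor of $\fa_i(\bx)$ of norm greater than $D_i$ by its complement, without changing the character. So the number in question is
\begin{equation}\label{eq:sum}
\sum_{\bx\in\cX(G,I)}\ \sum_{\fd\mid\fa(\bx)}\chi(\fd)\prod_iw_i(d_i,\bx),
\end{equation}
where
\[
w_i(d_i,\bx)=\begin{cases}\mathbf 1_{d_i\le D_i}+\mathbf 1_{d_i<m_i/D_i},&i\text{ non-split},\\
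\mathbf 1_{G^{n_i/3}\le d_i\le G^{2n_i/5}},&i\ge1\text{ split},\\
\mathbf 1_{d_0\le G^\eta},&i=0.\end{cases}
\]
Since $m_i$ is a fixed multiple of $F_i(\bx)$, these weights make sense for real $\bx$. Let $\Theta=(\log G)^{1/100}$. Call $\fd$ \emph{large} if no index is split and $d_i>D_i/\Theta$ for all $i$. Otherwise call $\fd$ \emph{small}.

\subsection{Level of distribution}
Let $\mathcal B$ be the set of divisors with $E_i/2<d_i\le E_i$ for all $i$, where $E_i\ll G^{n_i/2}$. Put $E=\prod E_i$. For $\bx\ne0$ let $j(\bx)=\gcd(s,t)$. We claim that, for $1\le Z\ll G$ and $K\ge1$,
\begin{equation}\label{eq:pairs}
\sum_{\fd\in\mathcal B}\ \sum_{\substack{\bx\in M_\fd,\ 0<|\bx|\le Z\\ j(\bx)\ge K}}\tau(j(\bx))\ll Z^2K^{-1/2}(\log G)^\epsilon+ZG^{1/2+\epsilon}.
\end{equation}
Write $\bx=j\bx'$ with $\bx'$ primitive, and $\fd=\fe\fd'$ with $N\fe=\gcd(d,j)$. Then $\bx'\in M_{\fd'}$, and there are $O(\tau(j)^C)$ choices for $\fe$.

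If $F^*(\bx')\ne0$, there are at most $\prod_i\Delta(\fa_i(\bx'))$ choices for $\fd'$. By Lemma \ref{lem:sieve} and Theorem \ref{thm:hooley}, the sum of this product over $|\bx'|\le Z/j$ is $O((Z/j)^2(\log G)^\epsilon)$. If $F^*(\bx')=0$, then $\bx'$ is one of the $O(1)$ primitive zeros of a linear factor $F_i$. In that case $\fd'=\fd_i'$, which leaves $O(G^{1/2})$ choices. Summing over $j$ proves \eqref{eq:pairs}.

Since $\lambda(M_\fd)\ll\sqrt E$, a dyadic summation of \eqref{eq:pairs} gives
\begin{equation}\label{eq:minima}
\sum_{\fd\in\mathcal B}\lambda(M_\fd)^{-1}\ll\sqrt E(\log G)^\epsilon+G^{1/2+\epsilon}.
\end{equation}

Consider the terms of \eqref{eq:sum} with small $\fd\in\mathcal B$, and put $K=(G^2/E)^{1/8}$. We detect primitivity by a M\"obius sum over $l\mid\bx$, where $l$ is prime to $W$. The lattice $M_\fd\cap l\Z^2$ has index $dl^2/\gcd(d,l)$. For $l\le K$ we apply \eqref{eq:dav} and then \eqref{eq:minima}. The terms with $l>K$ are bounded by \eqref{eq:pairs}. Extending the main term to all $l$ costs $O(G^2K^{-1/2})$, because $\sum_{\fd\in\mathcal B}\gcd(d,l)/d\ll\tau(l)^C$. The total error for $\mathcal B$ is therefore
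\[
\ll\big(KG\sqrt E+G^2K^{-1/2}\big)(\log G)^\epsilon+KG^{3/2+\epsilon}\ll G^2\Big(\frac E{G^2}\Big)^{1/16}(\log G)^\epsilon+G^{7/4+\epsilon}.
\]

If there is a split index, then some $i\ge1$ is split, and $E\ll G^{19/10+\eta}$. If there is none, then $E/G^2=\prod(E_i/D_i)$, where every factor is $O(1)$ and some factor is $O(1/\Theta)$. In both cases the errors sum to $o(G^2)$ over all dyadic boxes. Hence the small divisors contribute
\begin{equation}\label{eq:main}
c_W\int_{\substack{G<t\le2G\\s/t\in I}}\ \sum_{\fd\text{ small}}\frac{\chi(\fd)}{d}\prod_{p\mid d}\Big(1+\frac1p\Big)^{-1}\prod_iw_i(d_i,\bx)\,d\bx+o(G^2),
\end{equation}
where $c_W=W^{-2}\prod_{p\nmid W}(1-p^{-2})$.

\subsection{The main term}
Comparing Euler products, we have
\[
\sum_\fd\frac{\chi(\fd)}{\prod_id_i^{1+z_i}}\prod_{p\mid d}\Big(1+\frac1p\Big)^{-1}=\mathcal G((z_i))\prod_iL(1+z_i,\chi_i),
\]
where the Dirichlet series $\mathcal G$ converges absolutely for $\Re z_i\ge-1/4$. Moreover $\mathcal G(0)>0$, since every prime $p\nmid W$ exceeds $11$ and $F^*$ has at most five roots modulo $p$.

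For non-split $i$, the partial sums of the series $L(1,\chi_i)$ are bounded and tend to a positive limit. For split $i$, the partial sum up to $Z$ is a positive multiple of $\log Z$, plus $O(1)$. We expand $\mathcal G$ and apply dominated convergence. The sum in \eqref{eq:main}, taken over all $\fd$, is then $(c+o(1))(\log G)^{\rho-2}$ uniformly in $\bx$, for some $c>0$. In the same way, the large $\fd$ contribute $o(1)$ to this sum. So \eqref{eq:main} has the form stated in Proposition \ref{prop:count}.

\subsection{Large moduli}
It remains to show that the large $\fd$ contribute $o(G^2)$ to \eqref{eq:sum}. Here no index is split, and $r^*=r$. Put $\nu=r\log\log G$ and $\omega_2(\fa)=\sum_{\fp^e\|\fa}\min(e,2)$.

Suppose first that $\omega_2(\fa(\bx))>3\nu/2$. By Lemma \ref{lem:sieve} with $f=(3/2)^{\omega_2}$, the number of such $\bx$ is
\[
\ll G^2(\log G)^{r(\frac12-\frac32\log\frac32)}\ll G^2(\log G)^{-1/10}.
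\]
For each $\bx$, the sum over large $\fd$ is $O\big((\log\Theta)^r\prod_i\Delta(\fa_i(\bx);\chi_i)\big)$. By Cauchy--Schwarz, Lemma \ref{lem:sieve} and Theorem \ref{thm:hooley}, these $\bx$ contribute $O(G^2(\log G)^{-1/20+\epsilon})$.

Suppose next that $\omega_2(\fa(\bx))\le3\nu/2$. Then one of $\fd$ and $\fa(\bx)/\fd$, which we call $\fe$, has $\omega(\fe)\le3\nu/4$. We have $D_i/\Theta\ll N\fe_i\ll D_i\Theta$ for all $i$. So each $\fe$ arises from $O(1+G^2/N\fe)=O(\Theta^r)$ primitive vectors $\bx$. The standard bound
\[
\sum_{N\fe_i\le Z}(3/4)^{\omega(\fe_i)}\ll Z(\log Z)^{-1/4}
\]
shows that the number of $\fe$ is
\[
\ll G^2\Theta^r(\log G)^{r(-\frac14+\frac34\log\frac43)}\ll G^2\Theta^r(\log G)^{-3r/100}.
\]
These terms contribute $O(G^2(\log G)^{-r/100})$. This completes the proof of Proposition \ref{prop:count}.\qed

\section{Heights of the lines and rigidity}\label{sec:rigid}

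Let $C$ be a horizontal line. It meets the fibre over $\bx$ in $P_C=(u_j,v_j,\pm\ell_j(\bx))$. Define $\xi_C(\alpha)\in\bP^1(\C)$ by requiring that $\jmath_\alpha(\xi_C(\alpha)^2)$ be proportional to $(u_j,v_j,\pm\ell_j(\alpha,1))$. For $\alpha\in I_0$ these eight points are distinct, and they depend smoothly on $\alpha$.

Let $L$ be an admissible model of $\bx\in\cX(G,I_0)$, and let $g$ be a basis matrix of $\Lambda_L$. Put
\[
y_C=g^{-1}\xi_C(s/t).
\]
By \eqref{eq:param}, $y_C^2$ is proportional to $\iota^{-1}P_C$. Hence $y_C\in\bP^1(k)$, and the Galois group permutes the points $y_C$ as it permutes the lines.

For a prime $\fP$ of $k$ above $p\nmid W$, let $\|P_C\|_\fP$ be the least power $p^l$, with $l\in\Z$, such that $p^lP_C\in L\otimes\mathcal O_\fP$. Let $\cN_C$ be the product over $p\nmid W$ of the geometric mean of $\|P_C\|_\fP$ over $\fP\mid p$.

\begin{lemma}\label{lem:height}
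We have $G^{4/3}\ll\cN_C\ll G^{8/3}$. The absolute height of $y_C$ is $O(G^{5/6}\|g\|)$.
\end{lemma}

\begin{proof}
If $p\nmid mW$, then $\|P_C\|_\fP=1$. Now let $\fp^e\|\fa_i(\bx)$ with $i\ge1$ and $e\geq1$. The last coordinate of $P_C$ is a unit at $\fP$, because $\ell_j$ does not vanish at the roots of $F$. So if $\chi(\fp)=-1$, then $\|P_C\|_\fP=p^{e/2}$.

Suppose that $\chi(\fp)=1$. Then one of $Y_\pm(P_C)$ is a unit, and the other is divisible by $p^e$. The line $Y_-=0$ is the reduction modulo $\fP$ of a unique component $E_\fP$ of a singular fibre. Therefore
\[
\|P_C\|_\fP=\begin{cases}p^{a_p},&C\text{ meets }E_\fP,\\p^{e-a_p},&\text{otherwise.}\end{cases}
\]
The assignment $\fP\mapsto E_\fP$ is Galois equivariant. So $E_\fP$ runs uniformly over one Galois orbit of components as $\fP$ runs over the primes above $p$.

If $i$ is non-split, this orbit consists of all $2n_i$ components over the roots of $F_i$, and $C$ meets exactly half of them. So the primes dividing $m_i$ contribute $m_i^{1/2}$ to $\cN_C$.

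If $i$ is split, our labelling makes the orbit independent of $p$. Let $\vartheta$ be the proportion of it that meets $C$, and put $d_i=\prod_{p\mid m_i}p^{a_p}$. The contribution is then $d_i^\vartheta(m_i/d_i)^{1-\vartheta}$.

In both cases the contribution is $\gg G^{n_i/3}$ and $\ll G^{2n_i/3}$, by admissibility. This gives the bounds for $\cN_C$.

Finally we compute the height of $y_C^2$ from the vector $\iota^{-1}P_C$. The finite places outside $W$ contribute $\cN_C$, and those dividing $W$ contribute $O(1)$. By \eqref{eq:param}, every conjugate of this vector has length $O(\|g\|^2/G)$. So the square of the height of $y_C$ is $O(G^{5/3}\|g\|^2)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}(3)]
By Proposition \ref{prop:count}, it suffices to show that only $O(G^{2-\eta+\epsilon})$ admissible triples have $\lambda(\Lambda_L)<G^{-\eta/2}$. Each $\bx$ has $O(G^\epsilon)$ triples, so we only need to count the vectors $\bx$.

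A shortest vector $g\by$ of $\Lambda_L$ gives a point $P\in X(\Q)$ of height $O(G^{2-\eta})$, and $P$ determines $\bx$. By \eqref{eq:BS} for $X$, there are $O(G^{2-\eta+\epsilon})$ such points off the lines. The lines not defined over $\Q$ contain $O(1)$ rational points.

The fibre over $\bx$ is smooth, so the only case left is that $P$ lies on a horizontal line $C$ defined over $\Q$. We may take $P_C\in\Z^3$. Then $\iota(\by^2)=\mu P_C$ for some $\mu\in\Q^\times$. Since this vector lies in $L$, we have $|\mu|\gg\cN_C\gg G^{4/3}$. But its first two coordinates are $O(G)$ by \eqref{eq:param}. This is impossible for large $G$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}(4)]
Let $\Lambda$ and $\Lambda'$ come from $(\bx,L,d)$ and $(\bx',L',d')$. Put $\alpha=s/t$ and $\alpha'=s'/t'$. By submultiplicativity,
\[
n:=n(\Lambda_L,h^{-1}\Lambda_{L'})\le dd'B^{1/200}\le B^{1/100}.
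\]
Choose a reduced basis matrix $g$ of $\Lambda_L$, so that $\|g\|\ll G^{\eta/2}$. There is an integer matrix $\gamma$ of determinant $n$, with entries at most $n$ in absolute value, such that
\[
g'=n^{-1/2}hg\gamma
\]
is a basis matrix of $\Lambda_{L'}$. Note that $\|g'\|\ll n^{1/2}\|g\|$. For each horizontal line $C$, we compare two points of $\bP^1(k)$:
\[
y_C=g^{-1}\xi_C(\alpha),\qquad\gamma y_C'=\gamma g'^{-1}\xi_C(\alpha')=g^{-1}h^{-1}\xi_C(\alpha').
\]
By Lemma \ref{lem:height}, the product of their heights is
\[
\ll(GG')^{5/6}n^{3/2}\|g\|^2\ll B^{5/12+3/200+O(\eta)}.
\]
Their chordal distance is $O(\|g\|^2B^{-9/20})=O(B^{-9/20+O(\eta)})$. This holds for all eight lines, and so it holds at every infinite place of $k$.

For two distinct points of $\bP^1(k)$, the product formula shows that the geometric mean of these distances is $\gg$ the reciprocal of the product of the heights. We have $5/12+3/200<9/20$, and $\eta$ is small. So the two points are equal for large $B$. That is,
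\begin{equation}\label{eq:config}
h\,\xi_C(\alpha)=\xi_C(\alpha')\qquad\text{for all eight lines }C.
\end{equation}

Let $\phi_\alpha:\bP^1\to\bP^1$ send $\xi$ to the ratio $(u:v)$ of $\jmath_\alpha(\xi^2)$. This map has degree two, and it is branched exactly over the zeros of $q_\alpha$. It sends $\xi_C(\alpha)$ to $(u_j:v_j)$, which does not depend on $\alpha$. By \eqref{eq:config}, the maps $\phi_\alpha$ and $\phi_{\alpha'}\circ h$ agree at eight distinct points, so they are equal. Comparing branch points gives $[q_\alpha]=[q_{\alpha'}]$.

The map $\alpha\mapsto[q_\alpha]$ is an immersion on the compact interval $I_0$, and $|\alpha-\alpha'|\le B^{-9/20}$. Hence $\alpha=\alpha'$ for large $B$, and so $\bx=\bx'$. Now $h$ fixes eight points of $\bP^1(\C)$ and is close to the identity. Thus $h=1$.
\end{proof}

\section{The second moment}\label{sec:moment}

Put $\beta=\beta(B)=(B(\log B)^{\rho-1})^{-1/2}$. We use Lebesgue measure and the supremum norm in the coordinates $(\alpha,\zeta)$.

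\begin{prop}\label{prop:ubiq}
There are $c_4,C_4>0$ with the following property. Let $I\times J\subset I_0\times J_0$ be a rectangle, and let $B\ge B_0(I,J)$. Then a subset of $I\times J$ of measure at least $c_4|I||J|$ lies within $\beta$ of the points $P\in V(\Q)$ with $H(P)\le C_4B$ and $H(\pi(P))\ge B^{1/4}$.
\end{prop}

In this section implied constants do not depend on $I$ or $J$, and $B$ is large in terms of them. Let $\fm=(G,\bx,\Lambda)$ run over the triples in which $G\in[B^{1/4+\eta},B^{1/4+2\eta}]$ is a power of two, $\bx\in\cX(G,I)$ and $\Lambda\in\cL(\bx)$. Put
\[
\alpha_\fm=s/t,\qquad Y=\sqrt B/G,\qquad\delta=\delta_\fm=Y\sqrt\beta,\qquad S=B^\eta.
\]
Then $B^{-3\eta}\le\delta\le B^{-\eta}$ and $\lambda(\Lambda)\ge G^{-\eta}\ge B^{-\eta/3}$.

\subsection{The sets on a single fibre}
Cut $J$ into intervals $J_l=(\zeta_l-1/S,\zeta_l]$, discarding a shorter remainder. Put $b_l=a_Su_{-\zeta_l}$. Call $l$ \emph{good} for $\Lambda$ if $\lambda(b_l\Lambda)\ge\epsilon_0$, where $\epsilon_0$ is a small constant.

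At least half of the indices are good. Indeed, suppose that $l$ is not good and that $\zeta\in J_l$. Then $\Lambda$ has a primitive vector $\bz$ with
\[
|z_2|<2\epsilon_0\sqrt S,\qquad|z_1-\zeta z_2|<2\epsilon_0/\sqrt S.
\]
It follows that $|z_2|\gg B^{-\eta/3}$, and that $z_1/z_2$ is within $o(1)$ of $J$. There are $O(1+|J|Z^2)$ such vectors with $Z<|z_2|\le2Z$. Each accounts for a set of $\zeta$ of measure $O(\epsilon_0/(Z\sqrt S))$. Summing over dyadic $Z$ gives a total of $O(\epsilon_0^2|J|+B^{-\eta/6})$, which proves the claim for small $\epsilon_0$.

Let $E_\fm$ be the set of $\zeta$ in the good intervals for which there is a primitive $\bz\in\Lambda$ with
\begin{equation}\label{eq:E}
Y/2<z_2\le Y,\qquad|z_1/z_2-\zeta|<\beta.
\end{equation}
The slopes of distinct such vectors differ by at least $Y^{-2}>2\beta$. By \eqref{eq:dav} and M\"obius inversion, there are $\asymp Y^2/S$ of them in any interval of length $\asymp1/S$ that meets $J_0$. Therefore
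\begin{equation}\label{eq:Esize}
|E_\fm|\asymp|J|\delta_\fm^2.
\end{equation}

\subsection{Overlaps}
Let $R=B^{C_1\eta}$, where $C_1$ is a large absolute constant. Call $\fm$ and $\fm'$ \emph{linked} if $\bx=\bx'$ and $n(\Lambda,\Lambda')\le R^2$.

\begin{lemma}\label{lem:unlinked}
If $\fm,\fm'$ are not linked and $|\alpha_\fm-\alpha_{\fm'}|<2\beta$, then $|E_\fm\cap E_{\fm'}|\ll|J|\delta_\fm^2\delta_{\fm'}^2$.
\end{lemma}

\begin{proof}
Fix a smooth function $\varpi\ge0$, supported in $[1/4,4]$ and equal to $1$ on $[1/2,2]$. For a unimodular lattice $M$, put
\[
\varphi_\delta(M)=\sum_{\bz\in M\text{ primitive}}\varpi(|\bz|/\delta).
\]
This function is smooth and compactly supported. Its mean is $O(\delta^2)$, by Siegel's formula. If $\zeta\in E_\fm$, then \eqref{eq:E} gives $\varphi_\delta(a_{1/\beta}u_{-\zeta}\Lambda)\ge1$. The function $\varphi=\varphi_\delta\otimes\varphi_{\delta'}$ on $\mathcal Y$ has $\mathcal S(\varphi)\ll B^{O(\eta)}$. We choose $C_1$ so that $\mathcal S(\varphi)R^{-\kappa}\ll\delta^2\delta'^2$.

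Let $l$ be good for both lattices. Then $y_0=(b_l\Lambda,b_l\Lambda')$ lies in a fixed compact set. Put $T=1/(\beta S)$, so that $T\ge R^A$ for small $\eta$. We have
\[
a_{1/\beta}\,u_{-(\zeta_l-\zeta/S)}=a_Tu_\zeta b_l .
\]
So the first alternative of Theorem \ref{thm:LMW} gives $|E_\fm\cap E_{\fm'}\cap J_l|\ll\delta^2\delta'^2/S$. Summing over $l$ proves the lemma, once we exclude the second alternative.

In that alternative we have $b_l\Lambda=h_1\Lambda_1$ and $b_l\Lambda'=h_2\Lambda_2$, where $n(\Lambda_1,\Lambda_2)\ll R$ and $\|h_i-1\|\ll B^{-1/2+O(\eta)}$. Put $h=b_l^{-1}h_2h_1^{-1}b_l$. Since $\|b_l\|^2\ll S$, we get
\[
\|h-1\|\ll B^{-1/2+O(\eta)},\qquad n(\Lambda,h^{-1}\Lambda')=n(\Lambda_1,\Lambda_2)\ll R.
\]
For small $\eta$, Proposition \ref{prop:key}(4) gives $\bx=\bx'$ and $h=1$. Then $\fm$ and $\fm'$ are linked, contrary to assumption.
\end{proof}

\begin{lemma}\label{lem:linked}
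If $\fm,\fm'$ are linked and $n=n(\Lambda,\Lambda')$, then $|E_\fm\cap E_{\fm'}|\ll\delta^2(|J|n^{-1/3}+B^{-\eta})$.
\end{lemma}

\begin{proof}
The measure is at most $2\beta$ times the number of pairs of primitive vectors $\bz\in\Lambda$, $\bz'\in\Lambda'$ that satisfy \eqref{eq:E} for a common $\zeta\in J$. Such a pair has $|\det(\bz,\bz')|\le2\delta^2$. Put $M=\sqrt n\,\Lambda'$, so that $\Lambda/M$ is cyclic of order $n$.

Suppose that the vectors are parallel. Then $\sqrt n\,\bz'=j\bz$, where $j$ is the order of $\bz$ in $\Lambda/M$. Thus $j\mid n$ and $j\asymp\sqrt n$. For given $j$, the vector $\bz$ lies in a sublattice of $\Lambda$ of index $n/j$. So there are $O(\tau(n)(1+|J|Y^2/\sqrt n))$ parallel pairs, which is acceptable.

Otherwise, complete $\bz$ to a basis $(\bz,\bz^*)$ of $\Lambda$ of determinant one, with $|\bz^*|\ll Y$. Fix a reduced basis matrix $g\in\SL_2(\R)$ of $\Lambda$. Then $(\bz,\bz^*)=g\gamma$, where $\gamma\in\SL_2(\Z)$ and $\|\gamma\|\ll YB^{\eta/3}$. Write $\sqrt n\,\bz'=e_1\bz+e_2\bz^*$. The integers $e_1,e_2$ satisfy
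\[
|e_1|\ll\sqrt n,\qquad0<|e_2|\le2\delta^2\sqrt n.
\]
For fixed $e_1,e_2$, the condition $e_1\bz+e_2\bz^*\in M$ confines $\gamma$ to a proportion at most $\gcd(e_1,e_2,n)/n$ of $\SL_2(\Z/n\Z)$. The sum of these proportions is $O(\tau(n)\delta^2)$. Since $n\le B^{O(\eta)}$, we may apply \eqref{eq:NS}. The number of non-parallel pairs is therefore
\[
\ll Y^2B^{2\eta/3}\tau(n)\delta^2\ll Y^2B^{-\eta}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:ubiq}}
Let $I^*$ be the set of $\alpha\in I$ with $\lambda(a_{1/\beta}u_{-\alpha}\Z^2)\ge B^{-\eta/2}$. If $\alpha\in I\setminus I^*$, then $|s-\alpha t|\le B^{-\eta/2}\beta^{1/2}$ for some integers $s,t$ with $0<t\le B^{-\eta/2}\beta^{-1/2}$. Hence $|I\setminus I^*|\ll B^{-\eta}$. Put
\[
\mathcal A(\alpha)=\sum_{\fm:\,|\alpha_\fm-\alpha|<\beta}\delta_\fm^2,\qquad
\mathcal F(\alpha,\zeta)=\mathbf 1_{I^*}(\alpha)\sum_{\fm:\,|\alpha_\fm-\alpha|<\beta}\mathbf 1_{E_\fm}(\zeta).
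\]

For given $G$, the vectors $\bx$ that occur in $\mathcal A(\alpha)$ lie in the parallelogram
\[
\Omega=\{|s-\alpha t|\le2\beta G,\ |t|\le2G\}.
\]
It contains $O(\beta G^2)$ primitive vectors, and $\delta^2\beta G^2=\beta^2B\le1$. So $\mathcal A(\alpha)\ll B^\epsilon$ for every $\alpha$.

The matrix $a_{1/\beta}u_{-\alpha}$ maps $\Omega$ to a square of side $4G\sqrt\beta\ge B^{\eta-\epsilon}$. If $\alpha\in I^*$, it maps $\Z^2$ to a lattice with a basis of vectors of length $O(B^{\eta/2})$. So Lemma \ref{lem:sieve} applies to $\Omega$. Since $\#\cL(\bx)\le f_0(\fa(\bx))$, Proposition \ref{prop:key}(2) gives
\begin{equation}\label{eq:A}
\mathcal A(\alpha)\ll\sum_G\beta^2B(\log B)^{\rho-2}\ll1\qquad(\alpha\in I^*).
\end{equation}

There are $\asymp\log B$ values of $G$. By Proposition \ref{prop:key}(3),
\[
\int_I\mathcal A\gg\sum_G\beta\delta^2|I|G^2(\log B)^{\rho-2}\gg|I|.
\]
The set $I\setminus I^*$ contributes $O(B^{-\eta+\epsilon})$ to this integral. With \eqref{eq:Esize}, we obtain $\iint\mathcal F\gg|I||J|$.

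We turn to $\iint\mathcal F^2$. By Lemma \ref{lem:unlinked} and \eqref{eq:A}, the unlinked pairs contribute
\[
\ll|J|\int_{I^*}\mathcal A^2\ll|I||J|.
\]
By Lemma \ref{lem:linked} and Proposition \ref{prop:key}(2), the linked pairs contribute
\[
\ll\sum_G\beta\delta^2\sum_{\bx\in\cX(G,I)}\big(|J|f_0(\fa(\bx))+B^{-\eta+\epsilon}\big)\ll|I||J|.
\]
By Cauchy--Schwarz, $\mathcal F$ is nonzero on a set of measure $\gg|I||J|$. By \eqref{eq:E} and Proposition \ref{prop:key}(1), every point of this set is within $\beta$ of a rational point of height $O(G^2Y^2)=O(B)$. That point lies over some $\bx$ with $t>G\ge B^{1/4}$.\qed

\section{Proof of Theorems \ref{thm:quartic} and \ref{thm:cubic}}\label{sec:proof}

\subsection{Convergence}
In the quartic case, suppose that $\Sigma_\sigma(\psi)<\infty$. By \eqref{eq:BS} and the monotonicity of $\psi$, the series $\sum_{P\in U(\Q)}\psi(H(P))^\sigma$ converges. Hence $\cH^\sigma(\cW(\psi))=0$.

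\subsection{Divergence for $\sigma=2$}
This is the usual deduction from local ubiquity \cite{BDV}. In both cases $\cV$ is a union of components of $V(\R)$, by \cite{SS} applied to $X$. So almost every point of $\cV$ is interior to a rectangle $I_0\times J_0$ of the kind fixed in \S\ref{sec:red} that does not meet the lines of $V$.

Let $Q$ be a closed square in the interior of this rectangle, and put $\beta_i=\beta(2^i)$. For large $i$, apply Proposition \ref{prop:ubiq} with $B=2^i$. Among the resulting rational points within $\beta_i$ of $Q$, choose a maximal $3\beta_i$-separated subset. It has $\asymp|Q|\beta_i^{-2}$ elements, and all of them lie in $U(\Q)$.

Let $A_i$ be the union of the balls around these points of radius
\[
\psi_i=\min\big(\beta_i,\,c_5\psi(C_42^i)\big).
\]
Here $c_5>0$ is small enough to absorb the distortion of the chart. Put $\mu_i=(\psi_i/\beta_i)^2$. Then $|A_i|\asymp|Q|\mu_i$, and $\Sigma_2(\psi)=\infty$ implies that $\sum\mu_i=\infty$.

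For $i<j$, each ball of $A_i$ meets $O(1+\psi_i^2/\beta_j^2)$ balls of $A_j$. Hence
\[
|A_i\cap A_j|\ll|Q|\big(\mu_i\mu_j+2^{i-j}\mu_j\big).
\]
The Borel--Cantelli lemma for quasi-independent sets gives $|\limsup A_i|\gg|Q|$, with a constant independent of $Q$.

We have $H(\pi(P))\ge2^{i/4}$ for the centres $P$ of $A_i$, so each rational point is used only finitely often. As $\psi$ is non-increasing, $\limsup A_i\subset\cW(\psi)\cap Q$. By Lebesgue's density theorem, $\cW(\psi)$ has full measure in $I_0\times J_0$. It therefore has full measure in $\cV$.

\subsection{Divergence for $\sigma<2$}
We may assume that $\psi\to0$, since otherwise $\cW(\psi)=\cV$. The mass transference principle of Beresnevich and Velani \cite{BV} says the following. Let $r_i\to0$, and suppose that $\limsup B(z_i,r_i^{\sigma/2})$ has full Lebesgue measure in a nonempty open subset of $\R^2$. Then $\limsup B(z_i,r_i)$ has infinite $\cH^\sigma$-measure.

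We apply this in one of our charts, to the points $P\in U(\Q)$ with radii $c_5\psi(H(P))$. The hypothesis holds by the case $\sigma=2$, since $\Sigma_2(c\psi^{\sigma/2})=c^2\Sigma_\sigma(\psi)=\infty$ for every $c>0$. This proves both theorems.

Corollary \ref{cor} follows by evaluating $\Sigma_\sigma$ for the functions in its statement. Rational points on the lines may be included there, because they accumulate only on the lines.\qed

\begin{thebibliography}{99}

\bibitem{BDV} V. Beresnevich, D. Dickinson and S. Velani, \emph{Measure theoretic laws for lim sup sets}, Mem. Amer. Math. Soc. 179 (2006).

\bibitem{BV} V. Beresnevich and S. Velani, \emph{A mass transference principle and the Duffin--Schaeffer conjecture for Hausdorff measures}, Ann. of Math. (2) 164 (2006).

\bibitem{BT12} R. de la Bret\`eche and G. Tenenbaum, \emph{Oscillations localis\'ees sur les diviseurs}, J. Lond. Math. Soc. (2) 85 (2012).

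\bibitem{BT13} R. de la Bret\`eche and G. Tenenbaum, \emph{Sur la conjecture de Manin pour certaines surfaces de Ch\^atelet}, J. Inst. Math. Jussieu 12 (2013).

\bibitem{BS} T. D. Browning and E. Sofos, \emph{Counting rational points on quartic del Pezzo surfaces with a rational conic}, Math. Ann. 373 (2019).

\bibitem{Daniel} S. Daniel, \emph{On the divisor-sum problem for binary forms}, J. Reine Angew. Math. 507 (1999).

\bibitem{Drutu} C. Dru\c tu, \emph{Diophantine approximation on rational quadrics}, Math. Ann. 333 (2005).

\bibitem{FKMS} L. Fishman, D. Kleinbock, K. Merrill and D. Simmons, \emph{Intrinsic Diophantine approximation on quadric hypersurfaces}, J. Eur. Math. Soc. 24 (2022).

\bibitem{FMT} J. Franke, Yu. I. Manin and Y. Tschinkel, \emph{Rational points of bounded height on Fano varieties}, Invent. Math. 95 (1989).

\bibitem{FLS} C. Frei, D. Loughran and E. Sofos, \emph{Rational points of bounded height on general conic bundle surfaces}, Proc. Lond. Math. Soc. (3) 117 (2018).

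\bibitem{GGN} A. Ghosh, A. Gorodnik and A. Nevo, \emph{Metric Diophantine approximation on homogeneous varieties}, Compos. Math. 150 (2014).

\bibitem{Isk} V. A. Iskovskikh, \emph{Minimal models of rational surfaces over arbitrary fields}, Izv. Akad. Nauk SSSR Ser. Mat. 43 (1979).

\bibitem{KM} D. Kleinbock and K. Merrill, \emph{Rational approximation on spheres}, Israel J. Math. 209 (2015).

\bibitem{Lang} S. Lang, \emph{Report on diophantine approximations}, Bull. Soc. Math. France 93 (1965).

\bibitem{LMW} E. Lindenstrauss, A. Mohammadi and Z. Wang, \emph{Effective equidistribution for some one parameter unipotent flows}, Ann. of Math. (2) 202 (2025); arXiv:2211.11099.

\bibitem{MS} J. Marklof and A. Str\"ombergsson, \emph{Power-law distributions for the free path length in Lorentz gases}, J. Stat. Phys. 155 (2014).

\bibitem{NT} M. Nair and G. Tenenbaum, \emph{Short sums of certain arithmetic functions}, Acta Math. 180 (1998).

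\bibitem{NS} A. Nevo and P. Sarnak, \emph{Prime and almost prime integral points on principal homogeneous spaces}, Acta Math. 205 (2010).

\bibitem{SS} P. Salberger and A. N. Skorobogatov, \emph{Weak approximation for surfaces defined by two quadratic forms}, Duke Math. J. 63 (1991).

\bibitem{dS} N. de Saxc\'e, \emph{Groupes arithm\'etiques et approximation diophantienne}, habilitation thesis, 2020.

\bibitem{Shiu} P. Shiu, \emph{A Brun--Titchmarsh theorem for multiplicative functions}, J. Reine Angew. Math. 313 (1980).

\bibitem{Sofos} E. Sofos, \emph{Hooley's $\Delta$-function over number fields}, Q. J. Math. 69 (2018).

\end{thebibliography}
\end{document}
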